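# Natural definitions of the PA degrees and the Turing jump, and the definability of lowness below 0′

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the PA degrees by a short order-theoretic property of the Turing degrees that involves no coding. From it we obtain a natural $\Pi_4$ definition of the Turing jump, valid in every jump ideal. We also prove that the low degrees and the PA degrees are definable without parameters in the degrees below $0'$. Hence all the jump classes are definable there. The underlying fact is that the join operation on the Turing degrees determines Miller's continuous degrees.

## 1. Introduction

Let $\mathcal D$ be the upper semilattice of Turing degrees. Write $a\ll p$ if $p$ is PA relative to $a$, that is, if $p$ computes a path through every infinite $a$-computable binary tree. A *jump ideal* is an ideal of $\mathcal D$ closed under the jump. Quantifiers are counted in the language $\{\le,\vee\}$. Eliminating $\vee$ costs one further quantifier.

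### What was known

**PA degrees.** Day and Reimann [5] used neutral measures, which have nontotal continuous degree [4], to prove order-theoretic facts about PA degrees. They remarked that "a complete degree-theoretic characterization of the PA degrees is still not known". Andrews, Igusa, Miller and Soskova [1] later defined $\ll$ in the larger structure of the enumeration degrees.

A recent preprint of OpenAI [15] proves that $\mathcal D$ is rigid. By work of Slaman and Woodin [23], every relation on degrees that is definable in second-order arithmetic is then definable in $\mathcal D$, and this includes $\ll$. Such definitions work by coding arithmetic. They give no structural characterization, and they do not apply to $\mathcal D(\le 0')$.

**The jump.** Cooper [3] announced a natural definition of the jump, but Shore and Slaman [20] showed that the proposed property does not define it. They defined the jump using coding and metamathematical methods [19]. The simplest definition I know of is Shore's [17]. It is a $\Pi_8$ formula in $\{\le,\vee,\wedge\}$, it codes sets into degrees, and it works in jump ideals containing $0^{(\omega)}$. Finding a natural definition is a long-standing problem; see [16].

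**The degrees below $0'$.** Nies, Shore and Slaman [14] and Shore [18] showed that arithmetically definable relations invariant under the double jump are definable in $\mathcal D(\le0')$. This yields definitions of all the jump classes $\mathrm{Low}_n$ and $\mathrm{High}_n$ except $\mathrm{Low}_1$, which was left open. Slaman and Soskova [22] obtained definability with parameters. Ganchev and Soskova [6] settled the analogous problem for the enumeration degrees.

### What is new

Call intervals $[x,q]$ and $[g,r]$ of $\mathcal D$ *parallel* if $q\vee g=r\vee x$. For example, the intervals $[g,g\vee d]$, for a fixed $d$, are pairwise parallel.

Let $a\le p$ and $a\le x\le q$. Say that $[x,q]$ is *$p$-transportable over $a$*, written $\mathrm{Tr}(a,p,x,q)$, if for all $g,h\ge a$ with $g\not\le p$ and $h\not\le p$ there are $r,s$ such that

$$
g\le r\le g\vee p,\quad h\le s\le h\vee p,\quad\text{and }[x,q],\ [g,r],\ [h,s]\text{ are pairwise parallel.}\tag{$*$}
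$$

The obvious examples are the intervals $[x,x\vee d]$ with $d\le p$. We show that $p$ is PA relative to $a$ exactly when there are others. Put

$$
\theta(a,p,x,q):\quad a\le p\ \ \&\ \ a\le x\le q\ \ \&\ \ \mathrm{Tr}(a,p,x,q)\ \ \&\ \ (\forall d\le p)\ q\ne x\vee d .
$$

**Theorem A.** In $\mathcal D$, and in every jump ideal,
$$a\ll p\iff \exists x\,\exists q\ \theta(a,p,x,q).$$
Thus $\ll$ and the class of PA degrees are $\Sigma_3$ definable. No $\Sigma_2$ formula defines the PA degrees in $\mathcal D$.

**Theorem B.** In $\mathcal D$, and in every jump ideal, $b\le a'$ if and only if there are no $x\ge a$ and $p_0,p_1\le x\vee b$ with
$$x\ll p_0,\qquad x\ll p_1,\qquad p_0\wedge p_1=x .$$
Hence $b\le a'$ is $\Pi_3$ definable and $b=a'$ is $\Pi_4$ definable, by the same formulas in all jump ideals.

**Theorem C.** The relation $\ll$, the PA degrees and the low degrees are definable without parameters in $\mathcal D(\le 0')$. Consequently every class $\mathrm{Low}_n$ and $\mathrm{High}_n$ is definable there.

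The structural reason for these results is the following. A *translation* is a map $t$ from a co-countable subset of $\mathcal D$ into $\mathcal D$ such that $g\le t(g)$ and $t(g)\vee h=t(h)\vee g$ for all $g,h$ in its domain.

**Theorem D.** Every translation has the form $g\mapsto g\vee c$ for a unique continuous degree $c$, and every continuous degree occurs. The continuous degrees are thus isomorphic to the translations, ordered pointwise modulo countable sets.

The proofs do not use rigidity. Coding enters only in Theorem C, through the known definability of $\mathrm{Low}_2$.

## 2. Background

Write $\deg X$ for the Turing degree of $X$, and let $X^+=X\oplus\overline X$. For a string $\tau$, let $\tau^+$ be the finite part of $X^+$ determined by $\tau\subset X$. The map $X\mapsto X^+$ embeds $\mathcal D$ into the enumeration degrees, preserving order and join. We identify $\mathcal D$ with its image, the *total* degrees. A set $E$ is c.e. in $X$ if and only if $E\le_e X^+$. Degrees are total unless stated otherwise.

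An enumeration degree is *continuous* if it contains a set
$$C_\alpha=\{(n,y,z): y,z\in\mathbb Q,\ y<\alpha(n)<z\}$$
for some $\alpha\in[0,1]^\omega$. Total degrees are continuous.

We use the following published results, in relativized form where appropriate.

* **F1** (Miller [11]). $a\ll p$ if and only if there is a nontotal continuous $c$ with $a<c<p$.
* **F2** ([1]). If $c$ is continuous and $g\not\le c$ is total, then $c\vee g$ is total.
* **F3** ([1]). A set $E$ has continuous degree if and only if it is *codable*: there is an infinite binary tree whose complement is $\le_e E$ and such that $E$ is c.e. in each of its paths.
* **F4** (Kučera [9]; see [13, §4.2]). If $x\ll p_0$, $x\ll p_1$ and $p_0,p_1\le x'$, then some $d\le p_0,p_1$ is not below $x$.
* **F5** (Jockusch–Soare [8]). For each $x$ there are $p_0,p_1\gg x$ such that $p_0\le x'$, $p_1\le x''$, and $p_1$ is hyperimmune-free relative to $x$. These satisfy $p_0\wedge p_1=x$, because every degree in $(x,x']$ is hyperimmune relative to $x$ [12].
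* **F6** (Shore–Slaman [19]). If $b\not\le a'$, there is $x\ge a$, arithmetical in $a\vee b$, with $x''\le x\vee b$.
* **F7** (Simpson [21]). If $a\ll p$, there is $p_0$ with $a\ll p_0\ll p$.
* **F8** (Arslanov's criterion [2]). If $z$ is c.e. in $x$ and $x\ll z$, then $z=x'$.
* **F9** ([14], [18]). The class $\mathrm{Low}_2=\{w\le 0':w''=0''\}$ is definable without parameters in $\mathcal D(\le0')$.

We also use the Kuratowski–Ulam theorem, and the fact that a nonmeager Borel set is comeager in some basic open set.

**Lemma 1 (cancellation).** Let $u,v$ be enumeration degrees.

1. If $u\le v\vee\deg G$ for a nonmeager set of $G$, then $u\le v$.
2. Suppose that $u$ is continuous, that $u,v\le\deg P$, and that $X$ is 1-generic relative to $P$. If $u\le v\vee\deg X$, then $u\le v$.

*Proof.* Fix $V\in v$.

(1) Fix $U\in u$. For some enumeration operator $\Gamma$, the set $\{G:U=\Gamma(V\oplus G^+)\}$ is nonmeager, and hence dense in some $[\sigma]$. Then $U=\bigcup_{\tau\supseteq\sigma}\Gamma(V\oplus\tau^+)$, so $U\le_e V$.

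(2) Let $C_\alpha\in u$, with $C_\alpha=\Gamma(V\oplus X^+)$. Call $\tau$ *bad* if $\Gamma(V\oplus\tau^+)$ contains a triple $(n,y,z)$ with $\alpha(n)<y$ or $z<\alpha(n)$. Since $V$ and $C_\alpha$ are c.e. in $P$, so is the set of bad strings. No initial segment of $X$ is bad, so some $\sigma\subset X$ has no bad extension.

It follows that $(n,y,z)\in C_\alpha$ if and only if there are $\tau\supseteq\sigma$ and $(n,y_1,z_1)\in\Gamma(V\oplus\tau^+)$ with $y<y_1$ and $z_1<z$. Thus $C_\alpha\le_e V$. ∎

## 3. The descent lemma

The next lemma extracts a continuous degree from a relation between Turing degrees. Step 3 adapts the proof in [1] that almost total degrees are codable.

**Lemma 2 (descent).** Let $F_0,F_1:2^\omega\to2^\omega$ be Borel. Suppose that
$$F_0(G)\oplus H\equiv_T F_1(H)\oplus G$$
for comeager many $(G,H)\in[\sigma_0]\times[\sigma_1]$. Then there are $\sigma\supseteq\sigma_0$ and a continuous degree $c$ such that
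$$\deg(F_0(G)\oplus G)=c\vee\deg G$$
for comeager many $G\in[\sigma]$.

*Proof.* There are only countably many pairs of Turing functionals. So, after lengthening $\sigma_0$ and $\sigma_1$, we may fix $\{0,1\}$-valued functionals $\Theta_0,\Theta_1$ such that

$$
F_0(G)=\Theta_0(F_1(H),G)\quad\text{and}\quad F_1(H)=\Theta_1(F_0(G),H)\tag{1}
$$

for comeager many $(G,H)\in[\sigma_0]\times[\sigma_1]$. We take $\sigma$ to be this lengthened $\sigma_0$. For $i<2$, put

$$T_i=\{\rho:\ \rho\subset F_i(G)\text{ for nonmeager many }G\in[\sigma_i]\},$$

$$N_i=\{(\tau,n,k):\ \tau\supseteq\sigma_i\text{ and }\Theta_i(\rho,\tau)(n){\downarrow}=k\text{ for some }\rho\in T_{1-i}\}.$$

Clearly $N_i\le_e T_{1-i}$, and $N_i$ is closed under lengthening $\tau$. For comeager many $G\in[\sigma_i]$, all initial segments of $F_i(G)$ lie in $T_i$.

Call a triple $(\tau,n,k)$ *$i$-true* if $\tau\supseteq\sigma_i$ and $F_i(G)(n)=k$ for comeager many $G\in[\tau]$.

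**Step 1.** *(a) Every triple in $N_i$ is $i$-true. (b) For all $\tau\supseteq\sigma_i$ and $n$, there are $\tau'\supseteq\tau$ and $k$ with $(\tau',n,k)\in N_i$.*

By symmetry take $i=0$. Let $\rho\in T_1$ witness $(\tau,n,k)\in N_0$. By Kuratowski–Ulam and the definition of $T_1$, there is $H\in[\sigma_1]$ with $\rho\subset F_1(H)$ such that (1) holds for comeager many $G\in[\sigma_0]$. Every such $G$ extending $\tau$ has $F_0(G)(n)=k$. This proves (a).

For (b), choose $(G,H)\in[\tau]\times[\sigma_1]$ satisfying (1), with all initial segments of $F_1(H)$ in $T_1$. Let $\tau'\subset G$ extend $\tau$ and cover the use of $\Theta_0(F_1(H),G)(n)$.

**Step 2.** *If $Z\supseteq N_i$ consists of $i$-true triples, then*

$$
T_i=\{\rho:\ (\exists\tau\supseteq\sigma_i)(\forall n<|\rho|)\ (\tau,n,\rho(n))\in Z\}.\tag{2}
$$

The inclusion $\supseteq$ follows from the definition of $i$-true. Conversely, let $\rho\in T_i$. Choose $\tau\supseteq\sigma_i$ such that $\rho\subset F_i(G)$ for comeager many $G\in[\tau]$. Applying (b) repeatedly, extend $\tau$ to $\tau'$ so that for each $n<|\rho|$ some $(\tau',n,k_n)$ lies in $N_i$. By (a), $k_n=\rho(n)$. This proves (2).

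Taking $Z=N_i$ gives $T_i\le_eN_i\le_eT_{1-i}$. So $T_0,T_1,N_0,N_1$ all have the same enumeration degree. Call it $c$.

**Step 3.** *The degree $c$ is continuous.*

Identify the triples $(\tau,n,k)$ with $\tau\supseteq\sigma_0$ and $k<2$ effectively with the natural numbers. Say that $(\tau,n,0)$ and $(\tau',n,1)$ *conflict* if $\tau$ and $\tau'$ are comparable. Consider the tree of binary strings that neither assign $0$ to a member of $N_0$ nor assign $1$ to two conflicting triples. Its complement is $\le_e N_0\equiv_e T_0$. Its paths are the conflict-free supersets of $N_0$. By (a), $N_0$ itself is a path.

Let $Z$ be any path, and let $(\tau,n,k)\in Z$. No triple $(\tau',n,1-k)$ with $\tau'\supseteq\tau$ lies in $N_0$. By (b), the strings $\tau'$ with $(\tau',n,k)\in N_0$ are therefore dense above $\tau$. By (a), $(\tau,n,k)$ is $0$-true.

So (2) applies to $Z$, and $T_0$ is c.e. in $Z$. By F3, $c$ is continuous.

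**Step 4.** *The required equation holds.*

By (a) and (b), comeager many $G\in[\sigma_0]$ satisfy, for all $n$ and $k$,
$$F_0(G)(n)=k\iff(\exists\tau\subset G)\ (\tau,n,k)\in N_0 .$$
For these $G$ we have $\deg F_0(G)\le c\vee\deg G$.

Also, for comeager many $G\in[\sigma_0]$, equation (1) holds for comeager many $H\in[\sigma_1]$. For these $G$,
$$T_1=\{\rho:(\exists\tau\supseteq\sigma_1)\ \rho\subseteq\Theta_1(F_0(G),\tau)\}.$$
Hence $T_1$ is c.e. in $F_0(G)$, that is, $c\le\deg F_0(G)$. ∎

**Proof of Theorem D.** Let $c$ be continuous. By F2, $g\mapsto g\vee c$ is a translation on the co-countable set $\{g:g\not\le c\}$. Lemma 1(1) shows that $c\le c_1$ if and only if $g\vee c\le g\vee c_1$ for co-countably many $g$. This gives uniqueness and the statement about the order.

Now let $t$ be a translation. Fix $x\in\operatorname{dom}t$ and $P\in t(x)$. Then $t(g)\le t(g)\vee x=\deg P\vee g$ for all $g\in\operatorname{dom}t$. So for some index $i$ the set
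$$Y=\{G:\ \deg G\in\operatorname{dom}t\text{ and }\Phi_i^{P\oplus G}\text{ is a set of degree }t(\deg G)\}$$
is nonmeager. Choose $\sigma_0$ such that $Y$ is nonmeager in every $[\tau]\subseteq[\sigma_0]$. Let $F(G)=\Phi_i^{P\oplus G}$ when this is a set, and $F(G)=\emptyset$ otherwise.

The Borel set $B=\{(G,H):F(G)\oplus H\equiv_TF(H)\oplus G\}$ contains $Y\times Y$. Suppose it were meager in some $[\tau]\times[\tau']\subseteq[\sigma_0]^2$. By Kuratowski–Ulam, its section at some $G\in Y\cap[\tau]$ would be meager in $[\tau']$, although that section contains $Y$. Hence $B$ is comeager in $[\sigma_0]^2$.

Lemma 2 now gives a continuous $c$ with $t(\deg G)=c\vee\deg G$ for nonmeager many $G\in Y$. For these $G$ and every $h\in\operatorname{dom}t$,
$$t(h)\vee\deg G=t(\deg G)\vee h=c\vee h\vee\deg G.$$
By Lemma 1(1), $t(h)=c\vee h$. ∎

## 4. Transportable intervals

In this section all formulas are evaluated in $\mathcal D$. Given $a\le p$ and $a\le x\le q$, let $\mathcal S(a,p,x,q)$ be the set of pairs $(G,H)$ such that $(*)$ has a solution $r,s$ for $g=a\vee\deg G$ and $h=a\vee\deg H$.

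**Proposition 3.** For $a\le p$ and $a\le x\le q$, the following are equivalent.

1. $\mathrm{Tr}(a,p,x,q)$.
2. $\mathcal S(a,p,x,q)$ is nonmeager.
3. $q=x\vee c$ for some continuous $c$ with $a\le c\le p$.

*Proof.* Fix $P\in p$.

(1)⇒(2). The set $\mathcal S$ contains every pair with $G,H\not\le_TP$.

(2)⇒(3). Let $\mathcal S_{ij}$ consist of the pairs $(G,H)$ for which $\Phi_i^{P\oplus G}$ and $\Phi_j^{P\oplus H}$ are sets whose degrees $r,s$ satisfy $(*)$. These Borel sets cover $\mathcal S$. So some $\mathcal S_{ij}$ is comeager in a box $[\sigma_0]\times[\sigma_1]$.

Let $F_0(G)=\Phi_i^{P\oplus G}$ and $F_1(H)=\Phi_j^{P\oplus H}$, with value $\emptyset$ where these are not sets. On $\mathcal S_{ij}$ we have $a\le r,s$ and $r\vee h=s\vee g$. Therefore $F_0(G)\oplus H\equiv_TF_1(H)\oplus G$ there.

Take $c$ and $\sigma$ from Lemma 2. Comeager many $G\in[\sigma]$ satisfy the conclusion of that lemma and have a nonempty section of $\mathcal S_{ij}$. For these $G$, the degree $r=\deg F_0(G)$ is above $\deg G$, so it equals $c\vee\deg G$. Then $(*)$ gives
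$$a\le c\vee\deg G\le p\vee\deg G,\qquad c\vee x\vee\deg G=q\vee\deg G .$$
By Lemma 1(1), $a\le c\le p$ and $c\vee x=q$.

(3)⇒(1). If $g,h\not\le p$, then $g,h\not\le c$. By F2, the degrees $r=g\vee c$ and $s=h\vee c$ are total. They satisfy $(*)$. ∎

**Proposition 4.**

1. If $\theta(a,p,x,q)$, then $a\ll p$.
2. If $a\ll p$, there are $x,q$ with $\theta(a,p,x,q)$ and $(p\vee q)'=p'$.

*Proof.* (1) Take $c$ as in Proposition 3(3). By the last clause of $\theta$, $c$ is not total. So $a<c<p$, and F1 applies.

(2) By F1, choose a nontotal continuous $c$ with $a<c<p$. Fix $P\in p$ and a set $X\le_TP'$ that is 1-generic relative to $P$. Then $X\not\le_TP$ and $(P\oplus X)'\equiv_TP'$. Put
$$x=a\vee\deg X,\qquad q=c\vee\deg X=c\vee x .$$
By F2, $q$ is total. Since $p\vee q=\deg(P\oplus X)$, we have $(p\vee q)'=p'$. Proposition 3 gives $\mathrm{Tr}(a,p,x,q)$.

Suppose $q=x\vee d$ for a total $d\le p$. Then $c\vee\deg X=(a\vee d)\vee\deg X$. Applying Lemma 1(2) in both directions gives $c=a\vee d$. This contradicts the nontotality of $c$. ∎

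## 5. Transfer to ideals, and the proof of Theorem A

Proposition 3 uses Baire category, whereas an ideal may be countable. We need counterexamples to transportability inside the ideal. The next lemma supplies them. Its proof is a form of Robinson's guessing method.

**Lemma 5.** Suppose $W\le_TZ\le_TW'$ and $W''\le_TZ'$. If $\mathcal M\subseteq 2^\omega$ is a meager $\Sigma^0_3(W)$ class, then $Z$ computes a real outside $\mathcal M$.

*Proof.* Write $\mathcal M=\bigcup_e\bigcap_nU_{e,n}$, where the $U_{e,n}$ are uniformly $\Sigma^0_1(W)$. Call $(\tau,n)$ *$e$-good* if $[\tau]\cap U_{e,n}=\emptyset$. Failure of $e$-goodness is uniformly c.e. in $W$.

For all $e$ and $\sigma$ there is an $e$-good $(\tau,n)$ with $\tau\supsetneq\sigma$. Otherwise every $U_{e,n}$ would be dense in $[\sigma]$, and $\mathcal M$ would be comeager there.

Let $V_i^Z$ be the $i$th $Z$-c.e. set. Consider the statement
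$$Q(i,e):\quad (e,\tau,n)\in V_i^Z\text{ for some $e$-good }(\tau,n).$$
Since $Z\le_TW'$, this is $\Sigma^0_1(W')$. So it is decidable in $W''$, and hence in $Z'$. By the limit lemma there is a total $Z$-computable $\{0,1\}$-valued $f$ such that $\lim_t f(i,e,t)$ is the truth value of $Q(i,e)$.

Using $Z$, we construct strings $\sigma_0\subsetneq\sigma_1\subsetneq\cdots$ and enumerate a set $V$. By the recursion theorem, the construction may use an index $i$ with $V=V_i^Z$. Let $\sigma_0$ be empty.

At step $k=\langle e,j\rangle$, run through the pairs $(\tau,n)$ with $\tau\supsetneq\sigma_k$ in an effective order of type $\omega$. For the current pair, put $(e,\tau,n)$ into $V$. Then search for the least $t\ge k$ such that either $f(i,e,t)=1$, or $(\tau,n)$ is seen within $t$ steps not to be $e$-good. If $f(i,e,t)=1$, *accept* the pair: set $\sigma_{k+1}=\tau$ and end the step. Otherwise move to the next pair.

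If the current pair is not $e$-good, the search ends. If it is $e$-good, then $Q(i,e)$ holds, so the search ends and the pair is accepted. Since an $e$-good pair exists, every step ends. Thus $G=\bigcup_k\sigma_k$ is computable in $Z$.

Fix $e$. Each step $k=\langle e,j\rangle$ finds some $t\ge k$ with $f(i,e,t)=1$. Hence $\lim_tf(i,e,t)=1$, and $Q(i,e)$ holds. So some $(e,\tau,n)$ with $(\tau,n)$ $e$-good was put into $V$. That pair was accepted, so $G\notin U_{e,n}$. As $e$ was arbitrary, $G\notin\mathcal M$. ∎

**Proposition 6.** Let $J$ be an ideal, let $a,p,x,q\in J$, and put $w=p\vee q$. Suppose that either

* $w'\in J$, or
* $J=\mathcal D(\le0')$ and $w''=0''$.

Then $\theta(a,p,x,q)$ holds in $J$ if and only if it holds in $\mathcal D$.

*Proof.* The clauses of $\theta$ other than $\mathrm{Tr}$ have the same truth value in $J$ and in $\mathcal D$. So assume $a\le p$ and $a\le x\le q$. If $\mathrm{Tr}$ holds in $\mathcal D$, it holds in $J$, because $r\le g\vee p$ and $s\le h\vee p$.

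Suppose $\mathrm{Tr}$ fails in $\mathcal D$. Fix $P\in p$ and $W\in w$. By Proposition 3, the class
$$\mathcal M=\{G\oplus H:\ (G,H)\in\mathcal S(a,p,x,q)\ \text{ or }\ G\le_TP\ \text{ or }\ H\le_TP\}$$
is meager.

It is also $\Sigma^0_3(W)$. Indeed, $W$ computes representatives of $a,p,x,q$. Membership in $\mathcal S$ asserts that there exist indices for sets $R\le_TP\oplus G$ and $S\le_TP\oplus H$, and indices for the finitely many reductions in $(*)$. Once these indices are fixed, totality and correctness of the computations form a $\Pi^0_2(W)$ condition on $(G,H)$. The other two clauses are treated in the same way.

Let $Z=W'$ in the first case and $Z=\emptyset'$ in the second. In both cases $\deg Z\in J$ and the hypotheses of Lemma 5 hold. So there is $G\oplus H\le_TZ$ outside $\mathcal M$. The degrees $g=a\vee\deg G$ and $h=a\vee\deg H$ lie in $J$, are not below $p$, and admit no solution of $(*)$. Thus $\mathrm{Tr}$ fails in $J$. ∎

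**Proof of Theorem A.** Let $J$ be a jump ideal. By Proposition 6, $\theta$ has the same meaning in $J$ as in $\mathcal D$. The witnesses in Proposition 4(2) are below $p'$, so they lie in $J$. Proposition 4 therefore gives the equivalence.

The formula $\theta$ is $\Pi_2$, so the definition is $\Sigma_3$. To define the PA degrees take $a=0$, that is, omit the conditions mentioning $a$.

The lower bound is a standard application of two theorems.

* Every finite lattice is isomorphic to an initial segment of $\mathcal D$ (Lerman [10]).
* Let $U\subseteq V$ be finite upper semilattices with $0$, with $U$ a downward closed subsemilattice of $V$. Then every embedding of $U$ into $\mathcal D$, as an upper semilattice with $0$, extends to $V$ (Jockusch–Slaman [7]).

Suppose $\exists\bar x\,\forall\bar y\,\psi(p,\bar x,\bar y)$ holds of a PA degree $p$, with $\psi$ quantifier-free. Let $U$ be the finite subsemilattice generated by $0$, $p$ and witnesses $\bar x$. Choose an initial segment $U^*$ isomorphic to $U$, and let $p^*,\bar x^*$ correspond to $p,\bar x$.

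For any tuple $\bar y$, the set $U^*$ is downward closed in the subsemilattice $V$ generated by $U^*$ and $\bar y$. So the isomorphism $U^*\to U$ extends to an embedding of $V$ into $\mathcal D$. It follows that $\psi(p^*,\bar x^*,\bar y)$ holds.

Hence the $\Sigma_2$ formula holds of $p^*$. But $p^*$ has only finitely many predecessors, so by F7 it is not PA. ∎

## 6. The jump

**Proof of Theorem B.** Work in a jump ideal $J$ containing $a$ and $b$.

Suppose $b\le a'$ and $x\ge a$. Then $x\vee b\le x'$. By F4, no two degrees below $x\vee b$ that are PA relative to $x$ have meet $x$.

Suppose instead that $b\not\le a'$. By F6 there is $x\ge a$ in $J$ with $x''\le x\vee b$. By F5 there are $p_0,p_1\le x''$, both PA relative to $x$, with $p_0\wedge p_1=x$. This proves the equivalence.

Thus $b\le a'$ is defined by the formula $\beta(a,b)$:
$$
(\forall x\ge a)(\forall p_0,p_1\le x\vee b)\ \bigl[(x\ll p_0\ \&\ x\ll p_1)\to(\exists d\le p_0,p_1)\ d\not\le x\bigr].
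$$
Replacing $\ll$ by its $\Sigma_3$ definition makes $\beta$ a $\Pi_3$ formula. Finally, $b=a'$ is defined by
$$\beta(a,b)\ \ \&\ \ \forall e\,\bigl(\beta(a,e)\to e\le b\bigr),$$
which is $\Pi_4$. ∎

## 7. The degrees below 0′

We begin with an observation that also appears in the proof of [5, Theorem 2.2]. For $a\le0'$,

$$
a\text{ is low}\iff a\ll0'.\tag{3}
$$

The forward direction holds because $a\ll a'$. The converse follows from F8, since $0'$ is c.e. in $a$.

**Proof of Theorem C.** We claim that, for $a,p\le 0'$, the relation $a\ll p$ holds if and only if

$$
\mathcal D(\le0')\models(\exists p_0\le p)\,\exists x\,\exists q\ \bigl[\,p_0\vee q\in\mathrm{Low}_2\ \ \&\ \ \theta(a,p_0,x,q)\,\bigr].\tag{4}
$$

By F9, this is a first-order condition without parameters.

Suppose (4) holds. By Proposition 6, $\theta(a,p_0,x,q)$ holds in $\mathcal D$. Proposition 4(1) gives $a\ll p_0$, and hence $a\ll p$.

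Conversely, suppose $a\ll p\le0'$. By F7, choose $p_0$ with $a\ll p_0\ll p$. Then $p_0\ll0'$, so $p_0$ is low by (3). Proposition 4(2) gives $x,q$ such that $\theta(a,p_0,x,q)$ holds in $\mathcal D$ and $(p_0\vee q)'=0'$. In particular $x,q\le0'$ and $p_0\vee q\in\mathrm{Low}_2$. By Proposition 6, $\theta(a,p_0,x,q)$ holds in $\mathcal D(\le0')$. This proves the claim.

The degrees $0$ and $0'$ are the least and greatest elements of $\mathcal D(\le 0')$. So the PA degrees are defined by $0\ll p$. By (3), the low degrees are defined by $a\ll0'$. The remaining jump classes are definable by [14] and [18]. ∎

## 8. Remaining questions

The definition of lowness in Theorem C uses coding, through F9. I do not know whether the $\mathrm{Low}_2$ clause can be dropped from (4). I also do not know whether the jump has a definition with three quantifiers, or whether the c.e. degrees have a natural definition of the kind given here.
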